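\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CL}{\mathcal L}
\newcommand{\CB}{\mathcal B}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\s}{\operatorname{c}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Semi-continuity of Lagrangian volume]{A Short Proof of Lower
  Semi-continuity of Lagrangian Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the volume of a closed monotone Lagrangian submanifold,
  measured in any compatible metric, is lower semi-continuous with
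  respect to the $\gamma$-distance, and hence the Hofer distance. This
  was conjectured by \c{C}ineli, Ginzburg and G\"urel, who proved it
  for tori and for highly symmetric K\"ahler manifolds by two
  different constructions. We replace both constructions by one
  explicit computation with the height functions of a tightly wound
  immersion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
The subject of this note is the behavior of the Riemannian volume of a
Lagrangian submanifold under perturbations that are small in the Hofer
or the spectral sense. Such a perturbation can increase the volume by
any amount. \c{C}ineli, Ginzburg and G\"urel conjectured in
\cite{CGG:Vol} that it can decrease the volume only slightly. They
proved this when the ambient manifold is K\"ahler with sufficiently
many isometries, and when the Lagrangian is a torus. The recent survey
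\cite[Sect.\ 4.3]{CGGM} records the same two cases. Here we give a
shorter argument, which covers both and proves the conjecture in
general.

We keep the strategy of \cite{CGG:Vol}. By the stability of barcodes,
a $\gamma$-small perturbation of $L$ has at least as many
intersections with a fixed transverse test Lagrangian as $L$ does. So
one looks for a family of test Lagrangians, called a tomograph, whose
average intersection number approximates the volume. This is the hard
part of \cite{CGG:Vol}. In the K\"ahler case the family is an orbit of
the isometry group. For a torus it consists of rapidly oscillating
graphs, and the average is studied indirectly, through equivariance
and homogenization of push-forward densities.

Our test Lagrangians are the graphs of the differentials of the height
functions of the immersion
\[
  j_k=\tfrac1k\big(e^{iku_1},\ldots,e^{iku_N}\big)\colon L\to\C^N,
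\]
where $u\colon L\to\R^N$ is an immersion and $k$ is large. The average
intersection number is then an explicit integral involving the shape
operator of $j_k$. The metric induced by $j_k$ does not depend on $k$,
while the shape operator grows linearly in $k$, and the required
estimates are read off from the leading term. No group action,
push-forward of densities or homogenization is needed. The Floer
theoretic input is the same as in \cite{CGG:Vol}, namely a theorem of
Kislev and Shelukhin \cite{KS}. We use none of the results proved in
\cite{CGG:Vol}.

Several ideas are borrowed. Tomographs built from immersions were
introduced in \cite{CGG:Entropy}. The use of high frequencies, of a
Weinstein neighborhood with orthogonal fibers and of Moser's theorem
follows the torus case of \cite{CGG:Vol}. Our integral formula is a
variant of the Chern--Lashof formula for total curvature \cite{CL},
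and a similar Jacobian appears in Brendle's work \cite{Br}. The maps
$j_k$ are spirals of the kind used by Nash \cite{Na}. Finally,
Nicolaescu \cite{Ni} showed, in a Gaussian setting, that the critical
points of high-frequency random functions recover the Riemannian
volume.

\subsection{Main results}
The setting is that of \cite{CGG:Vol}. Let $(M^{2n},\omega)$ be a
monotone symplectic manifold, closed or well-behaved at infinity; see
Section \ref{sec:conv}. Let $\CL$ be a Hamiltonian isotopy class of
closed connected monotone Lagrangian submanifolds with minimal Maslov
number at least 2. Weakly exact Lagrangians are allowed.

For a compactly supported Hamiltonian $G$, let $\varphi_G^t$ be its
flow, $\varphi_G$ the time-one map and $\bar G$ the Hamiltonian
generating $(\varphi_G^t)^{-1}$. For $L,L'\in\CL$, put
\[
  d_\gamma(L,L')=\inf\{\gamma(G)\mid \varphi_G(L)=L'\},
  \qquad \gamma(G)=\s(G)+\s(\bar G).
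\]
Here $\s$ is the spectral invariant of the fundamental class of $M$,
which gives the \emph{ambient} $\gamma$-distance. When $L$ is wide,
$\s$ may instead be the Lagrangian spectral invariant of the
fundamental class of $L$, which gives the \emph{interior}
$\gamma$-distance; see \cite{KS,LZ}. Everything below applies to
either choice.

Fix a compatible metric $g=\omega(\cdot,J\cdot)$ on $M$, and let
$\vol$ denote the $n$-dimensional volume with respect to $g$.

\begin{Theorem}
  \label{thm:main}
  Let $L\in\CL$ and let $U\subset M$ be an open set containing $L$. If
  $L_m\in\CL$ and $d_\gamma(L,L_m)\to0$, then
  \[
    \liminf_{m\to\infty}\vol(L_m\cap U)\geq\vol(L).
  \]
\end{Theorem}

This theorem is proved in Section \ref{sec:tomographs}. For $L=\T^n$
it is \cite[Thm.\ 1.3]{CGG:Vol}. Taking $U=M$, we obtain the
conjecture, and in particular \cite[Thm.\ 1.2]{CGG:Vol} without the
K\"ahler and symmetry assumptions.

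\begin{Corollary}
  The function $\vol$ on $\CL$ is lower semi-continuous with respect
  to $d_\gamma$ and to the Hofer distance. It extends to a lower
  semi-continuous function with values in $[0,\infty]$ on the
  $d_\gamma$-completion of $\CL$.
\end{Corollary}

Indeed, the Hofer distance dominates $d_\gamma$, and the extension is
given by the lower limit of $\vol$.

\begin{Remark}
  The authors of \cite{CGG:Vol} also expect $\vol(\,\cdot\cap U)$ to
  be lower semi-continuous at $L$ when $U$ does not contain $L$. We do
  not address that question.
\end{Remark}

\section{Preliminaries}

\subsection{Conventions and input from Floer theory}
\label{sec:conv}
Hamiltonians are compactly supported, and $G\#H$ generates
$\varphi_G^t\varphi_H^t$. The ground field is $\mathbb F_2$. If $M$ is
open, we impose the conditions at infinity listed in
\cite[Rmk.\ 2.1]{CGG:Vol}, for instance convexity. Here, as there,
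their only role is to make the following Floer theory available.

Fix $L\in\CL$ and let $H$ be such that $\varphi_H(L)\pitchfork L$. The
points of $\varphi_H(L)\cap L$ correspond to the time-one chords of
$H$ from $L$ to $L$. Let $r(H)$ be the number of chords that are
contractible relative to $L$. These chords generate a filtered Floer
complex. Its barcode $\CB(H)$, in which bars differing by a recapping
are counted once, consists of finitely many bars, all of positive
length, and
\begin{equation}
  \label{eq:count}
  r(H)=2\,\#\{\text{finite bars}\}+\#\{\text{infinite bars}\};
\end{equation}
see \cite{KS,UZ}. We use the following stability theorem.

\begin{Theorem}[Kislev--Shelukhin; {\cite[Sect.\ 1.1]{KS}}]
  \label{thm:KS}
  Suppose that $\varphi_H(L)$ and $\varphi_G\varphi_H(L)$ are
  transverse to $L$. Then in every degree, after a shift of action,
  the barcodes of $H$ and $G\#H$ are within bottleneck distance
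  $\gamma(G)/2$. This holds for the ambient $\gamma$ and, when $L$ is
  wide, for the interior $\gamma$.
\end{Theorem}

In particular, the bars of $\CB(H)$ longer than $\gamma(G)$ are
matched with distinct bars of $\CB(G\#H)$, finite with finite and
infinite with infinite.

\subsection{Input from integral geometry}
\label{sec:crofton}
Let $j\colon L\to\R^d$ be an immersion and $h$ the metric it induces
on $L$. We use $h$ to identify $T^*L$ with $TL$, and regard $T_xL$ as
a subspace of $\R^d$ with orthogonal complement $\nu_x$. Points of
$T^*L$ are written as $z=(x,y)$ with $y\in T_xL$, and $\pi(z)=x$. Let
$B\subset\R^d$ be the open unit ball and $D\subset T^*L$ the open unit
disk bundle.

For $s\in B$, let $K_s\subset T^*L$ be the graph of $df_s$, where
$f_s=\langle s,j\rangle$. The gradient of $f_s$ is the tangential
component of $s$. Hence $K_s\subset D$, and
\begin{equation}
  \label{eq:incidence}
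  (x,y)\in K_s\quad\Longleftrightarrow\quad
  s=y+\xi\ \text{ for some (unique) }\xi\in\nu_x.
\end{equation}
For $\xi\in\nu_x$, let $A_\xi\colon T_xL\to T_xL$ be the shape
operator, that is, the Hessian of $\langle\xi,j\rangle$ at $x$. Let
$X=d\pi$ and $Y$ be the linear maps $T_z(T^*L)\to T_xL$ sending a
vector to its horizontal and vertical components with respect to the
Levi-Civita connection of $h$.

\begin{Lemma}
  \label{lem:crofton}
  Let $Z\subset D$ be an $n$-dimensional submanifold with any
  Riemannian metric. Then $K_s\pitchfork Z$ for almost all $s\in B$,
  and
  \begin{equation}
    \label{eq:crofton}
    \int_B|Z\cap K_s|\,ds=
    \int_Z\ \int_{\xi\in\nu_x,\ |\xi|^2<1-|y|^2}
    \big|\det(Y-A_\xi X)\big|\,d\xi\,dz.
  \end{equation}
  Here $ds$ and $d\xi$ are Lebesgue measures, $dz$ is the Riemannian
  measure on $Z$, and the determinant is that of a map $T_zZ\to T_xL$
  in orthonormal bases.
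\end{Lemma}

\begin{proof}
  Let $E$ be the $d$-dimensional manifold of pairs $(z,\xi)$ with
  $z=(x,y)\in Z$, $\xi\in\nu_x$ and $|y|^2+|\xi|^2<1$. Define
  \[
    \Phi\colon E\to B,\qquad\Phi(z,\xi)=y+\xi.
  \]
  By \eqref{eq:incidence}, $|\Phi^{-1}(s)|=|Z\cap K_s|$. Along a curve
  in $E$ with $\dot z=v$, the tangential components of $\dot y$ and
  $\dot\xi$ are $Y(v)$ and $-A_\xi X(v)$, by the Gauss and Weingarten
  formulas. On the fibers of $E\to Z$, the derivative of $\Phi$ is the
  identity of $\nu_x$. Thus $d\Phi$ is block triangular, with Jacobian
  $|\det(Y-A_\xi X)|$, and \eqref{eq:crofton} is the area formula
  \cite[Sect.\ 3.2]{Fe} for $\Phi$.

  For $s=y+\xi$, the Hessian of $f_s$ at $x$ is $A_\xi$, so
  $T_zK_s=\ker(Y-A_\xi X)$. Therefore $K_s\pitchfork Z$ exactly when
  $s$ is a regular value of $\Phi$, and Sard's theorem applies.
\end{proof}

\section{From barcodes to volume}
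\label{sec:tomographs}
Fix $L\in\CL$. Suppose that we are given a Weinstein neighborhood $W$
of $L$, identified with a neighborhood of the zero section in $T^*L$,
and an immersion $j$ with $\overline D\subset W$. Then the graphs
$K_s$ lie in $M$, and for $L'\in\CL$ we set
\[
  I(L')=\int_B|L'\cap K_s|\,ds.
\]

\begin{Lemma}
  \label{lem:lsc}
  If $d_\gamma(L,L_m)\to0$, then $\liminf I(L_m)\geq I(L)$.
\end{Lemma}

\begin{proof}
  By Lemma \ref{lem:crofton}, for almost every $s$ the graph $K_s$ is
  transverse to $L$ and to all $L_m$. Fix such an $s$. Cutting off
  $\pm f_s\circ\pi$ outside $\overline D$, we obtain a Hamiltonian $H$
  with $\varphi_H^t(x,0)=(x,t\,df_s(x))$ for $t\in[0,1]$. Then
  $\varphi_H(L)=K_s$ and all chords of $H$ from $L$ to $L$ are
  constant, so $r(H)=|L\cap K_s|$.

  For large $m$, there is a Hamiltonian $G$ such that
  $\varphi_G(L_m)=L$ and $\gamma(G)=\gamma(\bar G)$ is smaller than
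  the length of every bar in $\CB(H)$. The map $\varphi_G$ sends the
  transverse pair $(L_m,K_s)$ to $(L,\varphi_G\varphi_H(L))$. By
  Theorem \ref{thm:KS} and \eqref{eq:count},
  \[
    |L_m\cap K_s|\geq r(G\#H)\geq r(H)=|L\cap K_s|.
  \]
  Now apply Fatou's lemma.
\end{proof}

It remains to choose $W$ and $j$ so that $I$ approximates a multiple
of the volume.

\begin{Theorem}
  \label{thm:bound}
  Given an open set $U\supset L$ and $\eta\in(0,1)$, one can choose
  $W$, $j$ and a constant $b>0$ so that
  \begin{itemize}
  \item[(i)] $I(L)\geq(1-\eta)\,b\vol(L)$;
  \item[(ii)] $I(L')\leq(1+\eta)\,b\vol(L'\cap U)$ for all $L'\in\CL$.
  \end{itemize}
\end{Theorem}

The proof is given in Section \ref{sec:proof}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
  By (ii), Lemma \ref{lem:lsc} and (i),
  \[
    (1+\eta)\liminf\vol(L_m\cap U)\geq\frac{\liminf I(L_m)}{b}
    \geq\frac{I(L)}{b}\geq(1-\eta)\vol(L).
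  \]
  Let $\eta\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:bound}}
\label{sec:proof}
We first compute the shape operator of $j_k$, then choose $u$ and $W$,
and finally substitute into \eqref{eq:crofton}.

\subsubsection*{Step 1}
Take any immersion $u=(u_1,\ldots,u_N)\colon L\to\R^N$. For $k\geq1$,
put
\[
  j_k=\tfrac1k\big(e^{iku_1},\ldots,e^{iku_N}\big)\colon
  L\to\C^N=\R^{2N}.
\]
The components of $dj_k$ are $ie^{iku_a}du_a$. So $j_k$ is an
immersion inducing the metric $h=\sum du_a^2$. In particular, $h$,
$D$, $X$ and $Y$ do not depend on $k$.

At a point $x\in L$, introduce orthonormal coordinates
$(p,q)\in\R^N\times\R^N$ on $\C^N$ by
$\xi_a=e^{iku_a(x)}(p_a+iq_a)$. Then, at $x$,
\[
  \langle\xi,dj_k\rangle=\sum q_a\,du_a,\qquad
  \langle\xi,\nabla^2j_k\rangle=-k\sum p_a\,du_a^2+\sum q_a\nabla^2u_a.
\]
Thus in these coordinates $\nu_x=\R^N\times du(T_xL)^\perp$ for every
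$k$, and
\begin{equation}
  \label{eq:shape}
  A_\xi=-kP_p+O(1)
\end{equation}
uniformly in $x\in L$ and $|\xi|\leq1$. Here $P_p$ is the symmetric
operator on $(T_xL,h)$ given by the quadratic form $\sum p_a\,du_a^2$.

Let $\sigma_h$ be the Riemannian density of $h$, and set
\[
  \tau(x)=\int_{(p,q)\in\nu_x,\ |p|^2+|q|^2<1}|\det P_p|\,dp\,dq,
  \qquad\mu=\tau\,\sigma_h.
\]
The function $\tau$ is independent of $k$. It is continuous, since the
integrand is continuous in $(x,p)$ and does not involve $q$. It is
positive, since $P_p=t\cdot\mathrm{id}$ for $p=(t,\ldots,t)$. Note
that replacing $u$ by $u\circ\phi$, for a diffeomorphism $\phi$ of
$L$, replaces $\mu$ by $\phi^*\mu$. Replacing $u$ by $\lambda u$, for
$\lambda>0$, replaces $\mu$ by $\lambda^n\mu$ and $D\subset T^*L$ by
$\lambda D$.

\subsubsection*{Step 2}
Fix $\eps>0$ with $(1+\eps)^2<1+\eta$, and let $\sigma$ be the
Riemannian density of $g|_L$.

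Since $g$ is compatible, $(TL)^\perp=J\,TL$ is Lagrangian. Hence there
is a Weinstein neighborhood $W\subset U$ whose fibers are
$g$-orthogonal to $L$; see the proof of \cite[Thm.\ 3.4.13]{MS}. At
the points of $L$, the map $d\pi$ is then the orthogonal projection
onto $TL$, which does not increase $n$-dimensional volume. After
shrinking $W$, we therefore have
\begin{equation}
  \label{eq:proj}
  \pi^*\sigma\leq1+\eps\quad
  \text{on all $g$-orthonormal $n$-frames in $TW$.}
\end{equation}

Next, choose a smooth positive density $\mu'$ on $L$ with
$\mu'\leq\mu\leq(1+\eps)\mu'$. By Moser's theorem, two smooth positive
densities of equal total mass on a closed connected manifold,
orientable or not, differ by a diffeomorphism; see \cite{Mo,BMPR}. So
$\phi^*\mu'$ is a constant multiple of $\sigma$ for some $\phi$.
Replace $u$ by $\lambda\,u\circ\phi$ with $\lambda>0$ small. Then
$\overline D\subset W$ and, for some constant $\kappa>0$,
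\begin{equation}
  \label{eq:moser}
  \kappa\,\sigma\leq\mu\leq(1+\eps)\,\kappa\,\sigma.
\end{equation}
From now on $W$ and $u$ are fixed, and only $k$ varies.

\subsubsection*{Step 3}
Let $L'\in\CL$. Since $K_s\subset D$, we can compute $I(L')$ by
applying \eqref{eq:crofton} to $j=j_k$ and $Z=L'\cap D$, with the
metric induced by $g$. The maps $X$ and $Y$ are bounded on $g$-unit
vectors over the compact set $\overline D$. By \eqref{eq:shape},
\begin{equation}
  \label{eq:leading}
  k^{-n}\big|\det(Y-A_\xi X)\big|
  =\big|\det\big(P_pX+O(1/k)\big)\big|
  =|\det P_p|\,|\det X|+O(1/k).
\end{equation}
The error is uniform in $z\in D$, in $|\xi|\leq1$ and in the $n$-plane
$T_zZ$. In particular, it is uniform in $L'$.

Enlarge the inner domain of integration in \eqref{eq:crofton} to the
whole unit ball of $\nu_x$. The integral of \eqref{eq:leading} over
this ball is $\tau(x)|\det X|+O(1/k)$, and $\tau(x)|\det X|$ is the
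value of $\pi^*\mu$ on a $g$-orthonormal basis of $T_zZ$. Hence, with
a constant $C$ independent of $k$ and $L'$,
\[
  k^{-n}I(L')\leq\int_Z\pi^*\mu+\frac Ck\vol(Z)
  \leq\Big((1+\eps)^2\kappa+\frac Ck\Big)\vol(L'\cap U),
\]
where we used \eqref{eq:proj}, \eqref{eq:moser} and $D\subset U$.

For $L'=L$ we have $y=0$, so the inner domain is already the whole
unit ball. The same computation then gives the lower bound
\[
  k^{-n}I(L)\geq\int_L\mu-\frac Ck\vol(L)
  \geq\Big(\kappa-\frac Ck\Big)\vol(L).
\]
For large $k$, these two inequalities give (ii) and (i) with $j=j_k$
and $b=\kappa k^n$.\qed

\begin{Remark}
  Suppose that $L=\T^n$, that $k$ is an integer and that the $u_a$ are
  the multivalued angular coordinates. Then the $K_s$ are the
  oscillating graphs of \cite[Sect.\ 4]{CGG:Vol}, and $\tau$ is
  constant by symmetry. Formula \eqref{eq:crofton} shows that this
  symmetry is not needed. For any $u$, the leading coefficient is
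  largest at $y=0$ simply because the ball $|\xi|^2<1-|y|^2$ is
  largest there, and its dependence on $x$ is absorbed by Moser's
  theorem.
\end{Remark}

\end{document}
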